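\documentclass[10pt]{amsart}
\usepackage[hmargin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Isom}{Isom}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{imain}{Theorem}
\renewcommand{\theimain}{\Alph{imain}}
\newtheorem{icor}[imain]{Corollary}
\theoremstyle{definition}
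\newtheorem{defi}[thm]{Definition}

\title{Exotic model spaces exist exactly in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simple Lie group has a non-standard CAT(0) model space if and only if its real rank is one. For every group of rank one, including those with property~(T), we construct a one-parameter family of such spaces in finite dimension.

In higher rank, uniqueness follows from a superrigidity theorem with arbitrary complete CAT(0) targets: a non-evanescent action of the group, or of a uniform lattice in it, fixes a point or preserves a convex copy of the symmetric space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $G$ be a connected non-compact simple Lie group with finite centre and let $K$ be a maximal compact subgroup. A \emph{model space} for $G$ is a proper CAT(0) space, not reduced to a point, with a continuous isometric $G$-action that is cocompact and minimal. Minimality means that there is no proper non-empty closed convex invariant subset. A model space is \emph{exotic} if it is not equivariantly homothetic to $G/K$. Both halves of the following statement will be sharpened below.

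\begin{imain}\label{thm:A}
The group $G$ admits an exotic model space if and only if it has real rank one. In that case it admits uncountably many finite-dimensional {\upshape CAT($-1$)} model spaces, no two of which are homothetic.
\end{imain}

The first exotic model spaces were found by Monod and Py~\cite{MP}, for the isometry group of real hyperbolic space. Their examples are infinite-dimensional. Theorem~\ref{thm:A} decides for every simple Lie group the question of Caprace and Monod~\cite[Question~7.2]{CM2} that motivated their work.

\subsection{Context}
A geodesically complete model space is never exotic~\cite[Theorem~7.4]{CM1}; see also Leeb~\cite{Leeb}. The spaces of~\cite{MP} are convex hulls in infinite-dimensional real hyperbolic space, and Monod~\cite{Mo2} later obtained analogous actions of $\mathrm{SU}(1,n)$ on infinite-dimensional complex hyperbolic space. Such constructions cannot reach the remaining simple groups, because a group with property~(T) has a fixed point in every real or complex hyperbolic space.

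In higher rank, the problem is one of geometric superrigidity. For Riemannian targets this is the work of Mok--Siu--Yeung~\cite{MSY} and Jost--Yau~\cite{JY}. It has been extended to targets with enough smooth structure to carry a Bochner formula: Euclidean and hyperbolic buildings~\cite{GS,DMV}, and Hilbert manifolds of finite telescopic dimension~\cite{Du}. Arbitrary complete CAT(0) targets were treated by Monod~\cite{Mo1} and Gelander--Karlsson--Margulis~\cite{GKM} for lattices in \emph{products} of groups. To our knowledge, no such theorem was available for a simple group.

\subsection{Results}
A continuous isometric action of a $\sigma$-compact locally compact group on a complete CAT(0) space $X$ is \emph{non-evanescent} if, for some compact subset $Q$ of the group, the function $x\mapsto\sup_{g\in Q}d(gx,x)$ has bounded sublevel sets. This notion comes from~\cite{Mo1}, where it is also shown that for proper $X$ it amounts to having no fixed point at infinity. We write $d_{G/K}$ for an invariant Riemannian distance on $G/K$.

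\begin{imain}\label{thm:B}
Suppose that $G$ has real rank at least two and acts continuously and non-evanescently by isometries on a complete {\upshape CAT(0)} space $X$. Then there are a $K$-fixed point $o\in X$ and a constant $c\geq 0$ such that
$$d(go,g'o)=c\,d_{G/K}(gK,g'K)\qquad(\forall\,g,g'\in G).$$
\end{imain}

Thus the orbit of $o$ is a point or a closed convex copy of the symmetric space. Nothing is assumed about the dimension of $X$, its local compactness or the extension of its geodesics. The result passes to uniform lattices.

\begin{icor}\label{cor:C}
Suppose that $G$ has real rank at least two and let $\Gamma<G$ be a uniform lattice.
\begin{enumerate}
\item If $\Gamma$ acts non-evanescently on a complete {\upshape CAT(0)} space $X$, then it fixes a point or there is a $\Gamma$-equivariant homothetic embedding $G/K\to X$.
\item Such an embedding exists whenever $\Gamma$ acts properly and cocompactly on a proper {\upshape CAT(0)} space $X$.
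\end{enumerate}
\end{icor}

In rank one, a small perturbation of a Riemannian metric already destroys this rigidity.

\begin{imain}\label{thm:D}
Suppose that $G$ has real rank one and let $n=\dim G/K$. There are pairwise non-homothetic {\upshape CAT($-1$)} model spaces $C_t$, for $0\leq t<t_0$, with $C_0=G/K$. Each $C_t$ is a convex subset of a Riemannian manifold with boundary of dimension $(n^2+3n-2)/2$. As $t\to0$, the space $C_t$ converges to $G/K$ in the pointed Gromov--Hausdorff topology.
\end{imain}

The proof of Theorem~\ref{thm:B} follows the local-to-global scheme of Garland~\cite{Ga}, whose non-linear form is due to Wang~\cite{Wa} and Izeki--Nayatani~\cite{IN}; see also Pansu~\cite{Pa}. This scheme requires a Poincar\'e inequality on links, with values in the target. Our main contribution, Theorem~\ref{thm:P}, is the sharp inequality of this kind for real flag manifolds and all CAT(0) targets, together with its case of equality. We obtain it by reducing to an inequality between derivatives, in the spirit of Bakry--\'Emery~\cite{BE}. The tools are the directional energies of Korevaar--Schoen~\cite{KS} and the resolvents of Jost~\cite{Jo}. For the case of equality we move a barycentre by means of the non-compact group, a device reminiscent of Hersch's argument~\cite{Her}.

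\medskip
Section~\ref{sec:P} proves the inequality and Section~\ref{sec:eq} treats equality. Theorem~\ref{thm:B} and the higher rank half of Theorem~\ref{thm:A} are proved in Section~\ref{sec:high}. Section~\ref{sec:one}, which can be read independently, proves Theorem~\ref{thm:D} and thereby the other half. Lattices are discussed in Section~\ref{sec:lat}.

\section{A Poincar\'e inequality for compact subgroups}\label{sec:P}

\subsection{Preliminaries from CAT(0) geometry}
All CAT(0) spaces below are complete, and all actions are isometric. The following facts can be found in~\cite{BH,KS,St}. Any four points satisfy
\begin{equation}\label{eq:Q}
\big|d(x,y')^2+d(x',y)^2-d(x,y)^2-d(x',y')^2\big|\leq 2\,d(x,x')\,d(y,y').
\end{equation}
A compactly supported probability measure $\nu$ has a barycentre $b(\nu)$, and
\begin{align}
\int d(x,\cdot)^2\,d\nu&\geq d(x,b(\nu))^2+\int d(b(\nu),\cdot)^2\,d\nu,\label{eq:var}\\
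d(b(\nu),b(\nu'))&\leq\int d(x,x')\,d\pi(x,x')\label{eq:W1}
\end{align}
for every point $x$ and every coupling $\pi$ of $\nu$ and $\nu'$. Products, ultralimits and spaces of $\mathrm{L}^2$-maps into CAT(0) spaces are CAT(0).

By a \emph{cone} we mean the Euclidean cone over a complete CAT(1) space. We denote its apex by $0$ and put $|x|=d(0,x)$ and $2\la x,y\ra=|x|^2+|y|^2-d(x,y)^2$. This product is concave and positively homogeneous in each variable. If $b=b(\nu)$ in a cone, then
$$\int\la b,\cdot\ra\,d\nu=|b|^2,\qquad \int d(b,\cdot)^2\,d\nu=\int|\cdot|^2\,d\nu-|b|^2.$$
Moreover $b=0$ if and only if $\int\la x,\cdot\ra\,d\nu\leq0$ for all $x$.

\subsection{Roots, alcoves and configurations}\label{sec:conf}
Until the end of Section~\ref{sec:high}, the real rank $r$ of $G$ is at least two. We refer to~\cite{Bou,Kn} for the structure theory. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, $\theta$ its involution and $\fa\se\fp$ a maximal abelian subspace, identified with its dual. Let $\Phi$ be the system of restricted roots and $M$ the centralizer of $\fa$ in $K$, with Lie algebra $\fm$. For $\beta\in\Phi$ put $\fk_\beta=\{\eta+\theta\eta:\eta\in\fg_\beta\}$. Choose $s_\beta\in\exp\fk_\beta$ inducing on $\fa$ the reflection in $\ker\beta$.

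The hyperplanes $\{\beta=m\}$, for $\beta\in\Phi$ and $m\in\Z$, cut $\fa$ into simplices called \emph{alcoves}. To a vertex $p$ we attach
$$\Phi_p=\{\beta\in\Phi:\beta(p)\in\Z\},\qquad \fh_p=\fm\oplus\fa\oplus\bigoplus_{\beta\in\Phi_p}\fg_\beta .$$
The subalgebra $\fh_p$ is $\theta$-stable and self-normalizing. Hence $\fh_p\cap\fk$ is the Lie algebra of a compact connected subgroup $L_p$, normalized by $M$; note that $L_0=K$.

The edges of an alcove issuing from $p$ generate a Weyl chamber of the rank $r$ root system $\Phi_p$. They therefore make non-obtuse angles with each other. These angles are acute if $\Phi_p$ is irreducible, in which case we call $p$ \emph{irreducible}.

Fix a vertex $p$ and an alcove containing it, and let $v_1,\dots,v_r$ be its edge vectors from $p$. We write $R,\fh,L,\fl$ for $\Phi_p,\fh_p,L_p,\fh_p\cap\fk$, and we order $R$ using this chamber. Let $L_i$ be the identity component of the stabilizer of $v_i$ in $L$. Its Lie algebra $\fl_i$ is the sum of $\fm$ and of the $\fk_\beta$ with $\beta\in R$ and $\beta(v_i)=0$. Define
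\begin{equation}\label{eq:mu}
a_i=\sum_{j\neq i}\frac{\la v_i,v_j\ra}{|v_i|^2},\qquad
\mu_i=r-1-a_i=\sum_{j\neq i}\frac{\la v_i,v_i-v_j\ra}{|v_i|^2},\qquad \mu=\sum_i\mu_i .
\end{equation}
These numbers are non-negative, and $\mu_i>0$ if the vertex $p+v_i$ is irreducible. We have $\sum_i\mu_i|v_i|^2=\sum_{i<j}|v_i-v_j|^2$, so that $\mu>0$.

\begin{defi}
A \emph{configuration} is a tuple $y=(y_1,\dots,y_r)$ in a CAT(0) space $Y$ with a continuous $L$-action, such that $L_i$ fixes $y_i$. We set
$$E(y)=\sum_{i<j}d(y_i,y_j)^2,\qquad V(y)=\min_{o\in Y^L}\sum_i\mu_i\,d(o,y_i)^2,\qquad D=E-V.$$
The minimizing point is the \emph{centre} of $y$. It is the barycentre of the average, with weights $\mu_i/\mu$, of the invariant probability measures on the orbits $Ly_i$. We call $y$ \emph{conical} if $Y$ is a cone and the centre is its apex.
\end{defi}

The basic example is $y_i=v_i$ in $\fh\cap\fp$, for which $D=0$.

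\begin{thm}\label{thm:P}
Let $y$ be a configuration.
\begin{enumerate}
\item We have $D(y)\geq0$.
\item Suppose that $R$ is irreducible and $D(y)=0$. Define $c\geq0$ by $V(y)=c^2\sum_i\mu_i|v_i|^2$. Then
$$d(y_i,ny_j)\geq c\,|v_i-nv_j|$$
for all $i,j$ and all $n$ in the group generated by the $s_\beta$ with $\beta\in R$.
\end{enumerate}
\end{thm}

Two observations will be used repeatedly. First, if every $y_i$ is $L$-fixed, then~\eqref{eq:var} and $\mu_i\leq r-1$ give
\begin{equation}\label{eq:trivial}
V(y)\leq\tfrac{r-1}{r}\,E(y).
\end{equation}
Second, let $o$ be the centre of a configuration $y$. The logarithm from $Y$ to the completed tangent cone at $o$ is equivariant, $1$-Lipschitz and preserves distances to $o$. By the first variation formula, it sends $y$ to a conical configuration with the same value of $V$. We call this the \emph{conical reduction} of $y$.

\subsection{Speeds}
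For $x\in Y$ and $\xi\in\fl$, subadditivity allows us to define
$$\sigma_x(\xi)=\sup_{s>0}\frac{d(x,e^{s\xi}x)}{s}=\lim_{s\to0^+}\frac{d(x,e^{s\xi}x)}{s}\ \in[0,\infty].$$
This is convex and lower semi-continuous in $x$. It is subadditive in $\xi$ by the Lie product formula. Fix an orthonormal basis $(\xi_a)$ of $\fl$, for the invariant inner product given by the Killing form of $\fg$, adapted to the decomposition $\fl=\fm\oplus\bigoplus_{\beta\in R^+}\fk_\beta$. Put
$$T(x)=\sum_a\sigma_x(\xi_a)^2 .$$

If $T(x)<\infty$, the orbit map of $x$ is $\sqrt{T(x)}$-Lipschitz. In that case, applying~\eqref{eq:Q} to $x$, $e^{s\xi}x$, $e^{s\eta}x$, $e^{s(\xi+\eta)}x$ and letting $s\to0$ gives
$$\sigma_x(\xi+\eta)^2+\sigma_x(\xi-\eta)^2\leq2\sigma_x(\xi)^2+2\sigma_x(\eta)^2.$$
Substituting $\xi\pm\eta$ for $\xi,\eta$ gives the opposite inequality. Thus, as in~\cite{KS}, $\sigma_x^2$ is a quadratic form and $T(x)$ is its trace. In particular the convex function $T$ is $L$-invariant.

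Points with $T<\infty$ are dense. Indeed, push forward to the orbit of $x$ a smooth probability density supported near $1\in L$. Its barycentre is close to $x$ and has a Lipschitz orbit map by~\eqref{eq:W1}.

For a configuration $y$ we write $\sigma_i=\sigma_{y_i}$ and $T(y)=\sum_iT(y_i)$. The next lemma is the source of the sharp constant.

\begin{lemma}\label{lem:key}
If $T(y)<\infty$, then
$$\sum_{i<j}\sum_a\big(\sigma_i(\xi_a)-\sigma_j(\xi_a)\big)^2\geq\sum_i\mu_i\,T(y_i).$$
If equality holds, then $\beta(v_j)\sigma_i(\xi_a)=\beta(v_i)\sigma_j(\xi_a)$ for all $i,j$ and all $\xi_a\in\fk_\beta$.
\end{lemma}

\begin{proof}
The product $\sigma_i(\xi_a)\sigma_j(\xi_a)$ vanishes unless $\xi_a\in\fk_\beta$ for some $\beta$ with $\beta(v_i)>0$ and $\beta(v_j)>0$. In that case
\begin{equation}\label{eq:amgm}
2\sigma_i(\xi_a)\sigma_j(\xi_a)\leq\frac{\beta(v_j)}{\beta(v_i)}\sigma_i(\xi_a)^2+\frac{\beta(v_i)}{\beta(v_j)}\sigma_j(\xi_a)^2.
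\end{equation}
Let $t_i(\beta)$ be the trace of $\sigma_i^2$ on $\fk_\beta$ and let $W_i$ be the stabilizer of $v_i$ in the Weyl group of $R$. The elements of $W_i$ are represented in $L_i$, so $t_i$ is $W_i$-invariant. Hence so is the linear form
$$v\longmapsto\sum_{\beta(v_i)>0}t_i(\beta)\,\frac{\beta(v)}{\beta(v_i)}.$$
The fixed space of $W_i$ is $\R v_i$, so this form equals $T(y_i)\la v_i,v\ra/|v_i|^2$. Summing~\eqref{eq:amgm} now yields $2\sum_{i<j}\sum_a\sigma_i(\xi_a)\sigma_j(\xi_a)\leq\sum_ia_iT(y_i)$, which is the desired inequality. Equality forces equality in~\eqref{eq:amgm}. If $\beta(v_i)\beta(v_j)=0$, both sides of the last assertion vanish.
\end{proof}

\subsection{Resolvents}
For $t>0$, let $J_tx$ be the unique minimizer of $tT(\cdot)+d(x,\cdot)^2$; see~\cite{Jo}. The map $J_t$ is $L$-equivariant, and hence takes configurations to configurations. By density, $J_tx\to x$ as $t\to0$.

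Let $z=J_tx$ and let $w$ be a point with $T(w)<\infty$. Compare $z$ with nearby points of the segment $[z,w]$, using the convexity of each speed and the CAT(0) inequality. This gives
\begin{equation}\label{eq:R}
\begin{split}
d(z,w)^2+d(x,z)^2-d(x,w)^2&\leq2t\sum_a\sigma_z(\xi_a)\big(\sigma_w(\xi_a)-\sigma_z(\xi_a)\big)\\
&\leq t\,\big(T(w)-T(z)\big).
\end{split}
\end{equation}
Take $w=z'=J_tx'$, add the symmetric inequality and use~\eqref{eq:Q}. We obtain
\begin{equation}\label{eq:contract}
d(z,z')^2\leq d(x,x')^2-2t\sum_a\big(\sigma_z(\xi_a)-\sigma_{z'}(\xi_a)\big)^2.
\end{equation}
If $Y$ is a cone with $L$-fixed apex, varying $z$ radially gives $tT(z)+|z|^2=\la x,z\ra$, that is,
\begin{equation}\label{eq:radial}
|x|^2=|z|^2+2tT(z)+d(x,z)^2.
\end{equation}

\begin{lemma}\label{lem:step}
Let $y$ be a conical configuration and let $z_i=J_ty_i$. Put
$$S=\sum_i\mu_iT(z_i),\qquad\Delta=\sum_id(y_i,z_i)^2,\qquad\Delta_\mu=\sum_i\mu_i\,d(y_i,z_i)^2\leq r\Delta.$$
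Then
$$E(z)\leq E(y)-2tS,\qquad V(z)\geq V(y)-2tS-2\Delta_\mu,\qquad T(z)\leq T(y)-\Delta/t.$$
\end{lemma}

\begin{proof}
The first inequality follows from~\eqref{eq:contract} and Lemma~\ref{lem:key}, and the third from the definition of $J_t$. The centre $b$ of $z$ satisfies $\mu|b|^2\leq\Delta_\mu$ by~\eqref{eq:W1}. Since $V(z)=\sum\mu_i|z_i|^2-\mu|b|^2$, the second follows from~\eqref{eq:radial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}(1)]
Suppose that $E<V$ for some configuration. After applying $J_t$ with $t$ small, we may assume that it has finite $T$. So for some $\eps>0$ the infimum $m$ of $(E+\eps T)/V$, over all configurations with $V>0$, is less than $1$.

Fix $t=\eps/4r$ and let $\delta>0$. By rescaling and conical reduction, there is a conical $y$ with $V(y)=1$ and $E(y)+\eps T(y)\leq m+\delta$. Lemma~\ref{lem:step} gives
$$m(1-2tS-2r\Delta)\leq mV(z)\leq E(z)+\eps T(z)\leq m+\delta-2tS-4r\Delta.$$
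Hence $2r\Delta\leq\delta$. Now let $\delta\to0$. The norms $|y_i|$ stay bounded, so~\eqref{eq:radial} shows that $T(z)\to0$. Thus each $y_i$ lies at distance $o(1)$ from an $L$-fixed point. Then~\eqref{eq:trivial} gives $1\leq m+o(1)$, a contradiction.
\end{proof}

\section{The case of equality}\label{sec:eq}
In this section $R$ is irreducible. We first prove Theorem~\ref{thm:P}(2) for Hilbert spaces. We then select an extremal counterexample and reach a contradiction by splitting off a Hilbertian part.

\subsection{Hilbert spaces}
Irreducibility enters through the following fact.

\begin{lemma}\label{lem:gen}
For any $\beta\in R$, the Lie algebra $\fl$ is generated by $\fm$ and the spaces $\fk_\gamma$ with $\gamma\in R\setminus\R\beta$.
\end{lemma}

\begin{proof}
Let $\fq$ be the sum of the corresponding $\fg_\gamma$. It is normalized by the sum of the other weight spaces of $\fh$, so $\fq+[\fq,\fq]$ is an ideal of $\fh$. By irreducibility, this ideal contains a coroot not orthogonal to $\beta$. It therefore contains $\fg_{\beta'}$ for each $\beta'\in R\cap\R\beta$. Thus $\fg_{\beta'}$ is spanned by brackets $[\eta,\eta']$ with $\eta\in\fg_\gamma$, $\eta'\in\fg_{\beta'-\gamma}$ and $\gamma\in R\setminus\R\beta$. Finally, $[\eta+\theta\eta,\eta'+\theta\eta']$ equals $[\eta,\eta']+\theta[\eta,\eta']$ modulo $\fk_{2\gamma-\beta'}$, and $2\gamma-\beta'\notin\R\beta$.
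\end{proof}

\begin{lemma}\label{lem:linear}
Let $f$ be a configuration with $D(f)=0$ in an orthogonal representation of $L$. Then all the inequalities of Theorem~\ref{thm:P}(2) hold for $f$, with equality.
\end{lemma}

\begin{proof}
Squared distances and $V$ are additive over isotypic components, and $D\geq0$ on each of them. The trivial component contributes nothing, by~\eqref{eq:trivial}. So we may assume that the representation is isotypic and non-trivial. Since the Casimir operator is a scalar,
$$\sum_a\Big(\sum_{i<j}|\xi_af_i-\xi_af_j|^2-\sum_i\mu_i|\xi_af_i|^2\Big)=0.$$
Hence equality holds in Lemma~\ref{lem:key}, and also in $\big||\xi_af_i|-|\xi_af_j|\big|\leq|\xi_af_i-\xi_af_j|$. It follows that $\beta(v_j)\,\xi f_i=\beta(v_i)\,\xi f_j$ for all $\xi\in\fk_\beta$. Let $\ell$ be the linear map on $\fa$ with $\ell(v_i)=f_i$. We have shown that, for $\xi\in\fk_\beta$, the vector $\xi\ell(v)$ is $\beta(v)$ times a vector independent of $v$.

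Let $s=s_\beta$ and $\ell'(v)=s\ell(v)-\ell(sv)$. By the above, $\ell'$ vanishes on $\ker\beta$. Let $\xi\in\fk_\gamma$ with $\gamma\in R\setminus\R\beta$. Since $\Ad(s^{-1})\xi\in\fk_{s\gamma}$, the vector $\xi\ell'(v)$ is $\gamma(sv)$ times a fixed vector. Evaluating on $\ker\beta$ shows that this fixed vector is zero. As $\fm$ also annihilates $\ell'(v)$, Lemma~\ref{lem:gen} gives $\ell'=0$.

Thus $\ell$ commutes with every $s_\beta$. The form $|\ell(v)|^2$ is invariant under the Weyl group and therefore equals $c^2|v|^2$. Consequently $|f_i-nf_j|=|\ell(v_i-nv_j)|=c|v_i-nv_j|$.
\end{proof}

\subsection{An extremal configuration}
Assume from now on that Theorem~\ref{thm:P}(2) fails for a configuration $y^0$, indices $i_0,j_0$ and an element $n$. Put $\lambda=|v_{i_0}-nv_{j_0}|^2/\sum\mu_i|v_i|^2$. For a parameter $\tau>0$, define
\begin{gather*}
U(y)=\min_{o\in Y^L}\sum_id(o,y_i)^2,\qquad P(y)=\sum_i\mu_i\min_{w\in Y}\big(\tau T(w)+d(y_i,w)^2\big),\\
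B(y)=\lambda\big(V(y)-2P(y)\big)-d(y_{i_0},ny_{j_0})^2 .
\end{gather*}
We have $P(y^0)\to0$ as $\tau\to0$, so we can fix $\tau$ with $B(y^0)>0$.

All our functionals scale quadratically with the metric, and all except $T$ are continuous in $y$. We have $P\leq V\leq rU$ and $E\leq2rU$. Equivariant $1$-Lipschitz maps do not increase $E$, $T$, $U$ or $P$. In particular, conical reduction does not decrease $B$.

We need a configuration whose orbits are regular to fourth order. The next lemma provides a criterion.

\begin{lemma}\label{lem:reg}
Suppose that $T(z)<\infty$ and that $T(w)\geq T(z)-A\,d(z,w)$ for all $w\in Y$. Then
$$d(e^{\xi}z,e^{-\xi}z)^2\geq4\sigma_z(\xi)^2-16A^2|\xi|^4\qquad(\forall\,\xi\in\fl).$$
\end{lemma}

\begin{proof}
Write $\xi=\rho\eta$ with $|\eta|=1$ and $\rho>0$. Let $l=d(e^\xi z,e^{-\xi}z)$ and $\delta=\sigma_z(\eta)^2-l^2/4\rho^2\geq0$. Let $w$ be the barycentre of the uniform measure on the arc $s\mapsto e^{s\eta}z$, $|s|\leq\rho$.

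A small shift of this arc amounts to transporting a short piece from one end to the other. So~\eqref{eq:W1} gives $\sigma_w(\eta)\leq l/2\rho$. By~\eqref{eq:W1} again, the form $\sigma_w^2$ is at most the average of the forms $\sigma_z^2\circ\Ad(e^{-s\eta})$. These all have the same trace on $\eta^\perp$. Hence $T(w)\leq T(z)-\delta$.

The arc is $\sigma_z(\eta)$-Lipschitz. By the CAT(0) inequality, each of its points lies within $\rho\sqrt\delta$ of the corresponding point of its chord. Thus both $z$ and $w$ lie within $\rho\sqrt\delta$ of the midpoint of the chord. The hypothesis gives $\delta\leq2A\rho\sqrt\delta$, which is the claim.
\end{proof}

\begin{prop}\label{prop:extremal}
There is a conical configuration $y$, with $T(y)<\infty$, that minimizes $U+T$ among all configurations with $D=0$ and $B\geq1$. It can be chosen so that, for some constant $C$,
\begin{equation}\label{eq:reg}
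d(e^{\xi}y_i,e^{-\xi}y_i)^2\geq4\sigma_i(\xi)^2-C|\xi|^4\qquad(\forall\,i,\ \forall\,\xi\in\fl).
\end{equation}
\end{prop}

\begin{proof}
For $0<\eps\leq1\leq\Lambda$, let $m=m(\eps,\Lambda)$ be the infimum of $N=U+\eps T+\Lambda D$ over configurations with $B\geq1$. Since $N\geq0$ by Theorem~\ref{thm:P}(1), scaling shows that $N\geq mB$ for every configuration.

Suppose that $m\leq A$. In this paragraph $C$ denotes constants that may depend on $A$, but not on $\eps$, $\Lambda$ or $t$. Let $0<t\leq\eps/4r\Lambda$. Choose a conical $y$ with $B(y)\geq1$ and $N(y)\leq m+t$, and take $z$ as in Lemma~\ref{lem:step}. We apply~\eqref{eq:R} to the minimizers defining $U(y)$ and $P(y)$, and find
$$U(z)\leq U(y)-2tT(z),\qquad P(z)\leq(1+t/\tau)P(y)-tS-\Delta_\mu .$$
Combining this with Lemma~\ref{lem:step} and the fact that $J_t$ is $1$-Lipschitz, we obtain
$$B(z)\geq1-Ct,\qquad N(z)\leq m+t-2tT(z)-\eps\Delta/2t .$$
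Since $N(z)\geq mB(z)$, it follows that
\begin{equation}\label{eq:apriori}
T(z)+\eps\Delta/t^2\leq C.
\end{equation}

We use this estimate twice. Approximating $y^0$ by configurations of finite $T$ shows that $\limsup_{\eps\to0}m(\eps,\Lambda)\leq U(y^0)/B(y^0)$ for every $\Lambda$. Taking $\eps$ and then $t$ small, the configuration $z$ above shows that $m(1,\Lambda)$ is bounded independently of $\Lambda$.

We may therefore take $\eps=1$, $\Lambda=1,2,\dots$ and $t=1/4r\Lambda$, with a single value of $A$. We obtain configurations $z^\Lambda$ in cones, with bounded norms and uniformly Lipschitz orbits, whose centres tend to the apex. The minimizing property of $J_t$ and the convexity of $T$ give
$$T(w)\geq T(z_i^\Lambda)-\frac{2\sqrt\Delta}{t}\,d(z_i^\Lambda,w)\qquad(\forall\,w).$$
By~\eqref{eq:apriori} and Lemma~\ref{lem:reg}, the $z^\Lambda$ satisfy~\eqref{eq:reg} with a uniform constant.

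Let $y$ be their ultralimit. We view it in the closed convex subcone of the ultralimit consisting of the points with continuous orbit map. By equicontinuity of the orbits, $y$ is conical and $E$ and $V$ pass to the limit. The speeds and the functionals $T$, $U$, $P$ can only drop in the limit; for $U$ and $P$, take the limit of the minimizing points. Hence $D(y)=0$, $B(y)\geq1$ and~\eqref{eq:reg} holds. Finally $U(y)+T(y)\leq\sup_\Lambda m(1,\Lambda)$, which is at most the value of $U+T$ on any configuration with $D=0$ and $B\geq1$.
\end{proof}

We fix this configuration $y$, in a cone $Y$, for the rest of the section. Constants may now depend on $y$.

\subsection{Moving the barycentre}
Let $H$ be the connected subgroup of $G$ with Lie algebra $\fh$. Let $H=L\exp(\fa)N_H$ be the Iwasawa decomposition given by $R^+$, and let $\kappa\colon H\to L$ be the projection. Each $L_i\exp(\fa)N_H$ is a subgroup. Therefore, for $g\in\exp\fa$ and $k\in L$, the formula
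$$\kappa(gkh)=\kappa(gk)\,h_{g,k}\qquad(h\in L_i)$$
defines a diffeomorphism $h\mapsto h_{g,k}$ of $L_i$. It depends smoothly on $(g,k)$ and is the identity when $g=1$.

Let $L$ act on $\mathrm{L}^2(L,Y)$ by right translations. The maps $y_i^g(k)=\kappa(gk)y_i$ form a configuration $y^g$. Its centre is a constant map, whose value we denote by $b_g\in Y$. Thus $b_1=0$. We shall show that this point moves to first order in $g$.

\begin{prop}\label{prop:move}
There are $\zeta\in\fa$, $c_0>0$ and a sequence of numbers $\eps\to0^+$ such that $|b_{\exp(\eps\zeta)}|\geq c_0\eps$.
\end{prop}

The proof consists in applying $D\geq0$ to perturbations of $y^g$ by midpoints of short chords. Fix an index $i$ and put $c_j(k)=\la y_i,ky_j\ra$. For small $\rho>0$, define a function on the closed unit ball $\BB$ of $\fl$ by
$$\psi_\rho(\xi)=-a_i\,\sigma_i(\xi)^2+\rho^{-2}\sum_{j\neq i}\big(2c_j(1)-c_j(e^{\rho\xi})-c_j(e^{-\rho\xi})\big).$$

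\begin{lemma}\label{lem:hess}
The functions $\psi_\rho$ are bounded in $C^{1,1}(\BB)$. For each unit vector $\xi$ we have, almost everywhere on $\BB$,
$$\partial_\xi^2\psi_\rho\leq2\Big(\sum_{j\neq i}\sigma_i(\xi)\sigma_j(\xi)-a_i\sigma_i(\xi)^2\Big)+C\rho^2 .$$
\end{lemma}

\begin{proof}
Let $\xi^{\mathrm l}$ and $\xi^{\mathrm r}$ denote differentiation along $k\mapsto e^{s\xi}k$ and $k\mapsto ke^{s\xi}$. By~\eqref{eq:Q},
$$|c_j(hkh')-c_j(hk)-c_j(kh')+c_j(k)|\leq d(y_i,hy_i)\,d(y_j,h'y_j).$$
Hence $|\xi^{\mathrm l}\eta^{\mathrm r}c_j|\leq\sigma_i(\xi)\sigma_j(\eta)$ in the sense of distributions, for all $\xi,\eta$. In particular $c_j$ is $C^{1,1}$.

In the chart $\eta\mapsto e^\eta$, the fields $\xi^{\mathrm l}$ and $\xi^{\mathrm r}$ are $\xi\mp\frac12[\eta,\xi]+O(|\eta|^2)$. So $\partial_\xi^2-\xi^{\mathrm l}\xi^{\mathrm r}$ has smooth coefficients, which are $O(|\eta|^2)$ in order two and $O(|\eta|)$ in order one. Since $\nabla c_j$ is Lipschitz, we obtain
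$$-\partial_\xi^2(c_j\circ\exp)(\eta)\leq\sigma_i(\xi)\sigma_j(\xi)+(\text{a linear form in }\eta)+C|\eta|^2 .$$
The linear form cancels when we add the values at $\eta$ and $-\eta$. This proves the inequality. The bound in $C^{1,1}$ follows since $\psi_\rho$ is even and vanishes at $0$.
\end{proof}

\begin{lemma}\label{lem:test}
Let $\Omega\se L$ be the image of a smooth local section of $L\to L/L_i$, with the measure coming from $L/L_i$. For all $\xi\in\BB$ and $g\in\exp\fa$,
$$\rho^2\int_\Omega\int_{L_i}\psi_\rho\big(\Ad(h_{g,k}^{-1})\xi\big)\,dh\,dk\ \geq\ -C\big(|b_g|^2+\rho^4\big).$$
\end{lemma}

\begin{proof}
Let $m_\xi$ be the midpoint of $e^{\rho\xi}y_i$ and $e^{-\rho\xi}y_i$. The CAT(0) inequality and~\eqref{eq:reg} give
$$d(m_\xi,y_i)\leq C\rho^2,\qquad|m_\xi|^2\leq|y_i|^2-\rho^2\sigma_i(\xi)^2+C\rho^4 .$$
By concavity, $2\la m_\xi,y_j\ra\geq c_j(e^{\rho\xi})+c_j(e^{-\rho\xi})$.

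Consider the function $F(x)=\sum_{j<l}d(x_j,x_l)^2-\sum_j\mu_j|x_j|^2$ on $Y^r$. It is $L$-invariant and $F(y)=0$. Its terms involving $x_i$ add up to $a_i|x_i|^2-2\sum_{j\neq i}\la x_i,x_j\ra$. Replacing $y_i$ by $m_\xi$ therefore gives a value of $F$ at most $\rho^2\psi_\rho(\xi)+C\rho^4$.

Define a configuration $u$ in $\mathrm{L}^2(L,Y)$ by setting $u_i(kh)=\kappa(gk)m_\xi$ for $k\in\Omega$ and $h\in L_i$, and leaving $y^g$ otherwise unchanged. Then $F(u(k))=0$ outside $\Omega L_i$. Translating by $\kappa(gkh)^{-1}$ shows that
$$F(u(kh))\leq\rho^2\psi_\rho\big(\Ad(h_{g,k}^{-1})\xi\big)+C\rho^4 .$$
The centre $b$ of $u$ satisfies $|b|\leq|b_g|+C\rho^2$ by~\eqref{eq:W1}. We conclude with Theorem~\ref{thm:P}(1), since $D(u)=\int_LF(u(k))\,dk+\mu|b|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
\emph{Step 1: the limit of $\psi_\rho$.} Let $\bar\psi_\rho$ be the average of $\psi_\rho$ under $\Ad(L_i)$. Lemma~\ref{lem:test} with $g=1$ gives $\bar\psi_\rho\geq-C\rho^2$. By Lemma~\ref{lem:hess}, the Laplacian of $\psi_\rho$ is at most $2e_i+C\rho^2$, where
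$$e_i=\sum_{j\neq i}\sum_a\sigma_i(\xi_a)\sigma_j(\xi_a)-a_iT(y_i).$$
Since $\psi_\rho(0)=0$, the mean value inequality forces $e_i\geq0$. This holds for every $i$, whereas Lemma~\ref{lem:key} says that $\sum e_i\leq0$. Thus all $e_i$ vanish and equality holds in Lemma~\ref{lem:key}. Moreover
\begin{equation}\label{eq:psibar}
\bar\psi_\rho\geq-C\rho^2\ \text{ on }\BB,\qquad\int_\BB\bar\psi_\rho=\int_\BB\psi_\rho\leq C\rho^2 .
\end{equation}

Since $D(y)=0$ and $V(y)>0$, inequality~\eqref{eq:trivial} shows that some $y_i$ is not $L$-fixed. We number the indices so that this is $y_1$, and take $i=1$ from now on. Along a sequence $\rho\to0$, the $\psi_\rho$ converge uniformly to a function $\psi$. It is superharmonic, vanishes at $0$ and has mean zero on $\BB$. Hence it is harmonic.

The upper bounds for $\partial^2_{\xi_a}\psi$ given by Lemma~\ref{lem:hess} add up to zero, so each of them is attained. Let $Q$ be the Hessian of $\psi$ at $0$, and let $v'=\sum_{j\neq1}v_j-a_1v_1\in v_1^\perp$. The case of equality in Lemma~\ref{lem:key} gives
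\begin{equation}\label{eq:Qdiag}
Q(\xi_a,\xi_a)=2\,\frac{\beta(v')}{\beta(v_1)}\,\sigma_1(\xi_a)^2\qquad(\xi_a\in\fk_\beta,\ \beta(v_1)>0).
\end{equation}

\smallskip
\emph{Step 2: the first order term.} Let $g=\exp(\eps\zeta)$ with $\zeta\in\fa$. The image of the Haar measure of $L_1$ under $h\mapsto h_{g,k}$ has density $1+\eps\chi_k+O(\eps^2)$, where $\chi_k$ has mean zero and depends continuously on $k$. Let $\omega\in v_1^\perp$ be the sum, with multiplicities, of the positive roots of $R$ that vanish on $v_1$. The Jacobian of $h\mapsto\kappa(gh)$ is the Poisson kernel~\cite[Ch.~I, Lemma~5.19]{Hel}. Differentiating it gives $\chi_1(h)=\la\Ad(h)\omega,\zeta\ra$. We claim that
$$\psi^\zeta(\xi)=\int_{L_1}\psi\big(\Ad(h^{-1})\xi\big)\,\la\Ad(h)\omega,\zeta\ra\,dh$$
is not identically zero for some $\zeta\in\fa$.

Let $\fp_1$ be the centralizer of $v_1$ in $\fh\cap\fp$. Since $\fp_1=\Ad(L_1)\fa$, it suffices to find such a $\zeta$ in $\fp_1$. For $\zeta\in\fp_1$, the equation $[A_\zeta\xi,v_1]=[\xi,\zeta]$ defines an endomorphism $A_\zeta$ of the orthogonal complement $\fl_1^\perp\se\fl$. If $\zeta\in\fa$, it acts on $\fk_\beta$ as the scalar $\beta(\zeta)/\beta(v_1)$. To a symmetric bilinear form $Q'$ on $\fl$ we associate $q(Q')\in\fp_1$ by
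$$\la q(Q'),\zeta\ra=\sum_{\xi_a\in\fl_1^\perp}Q'(A_\zeta\xi_a,\xi_a).$$
The map $q$ is linear and $L_1$-equivariant. It therefore sends the Hessian of $\psi^\zeta$ at $0$ to
$$\int_{L_1}\la\Ad(h)\omega,\zeta\ra\,\Ad(h)q(Q)\,dh .$$
As a linear function of $\zeta\in\fp_1$, this has trace $\la q(Q),\omega\ra$. By~\eqref{eq:Qdiag}, the trace equals $2\,\Sigma(v',\omega)$, where
$$\Sigma(v,w)=\sum_{\beta(v_1)>0}t_1(\beta)\,\frac{\beta(v)\beta(w)}{\beta(v_1)^2}.$$

The form $\Sigma$ is positive semi-definite and $W_1$-invariant. It is non-zero on $v_1^\perp$. Indeed, $y_1$ is not $L$-fixed, so Lemma~\ref{lem:gen} provides a root $\beta$ with $t_1(\beta)>0$ that is not proportional to $v_1$. Decompose $v_1^\perp$ according to the irreducible components of the root system $R\cap v_1^\perp$. Then $\Sigma$ is a non-zero combination, with non-negative coefficients, of the inner products on these components. On each component $v'$ and $\omega$ are both strictly dominant, and so have positive inner product. Thus $\Sigma(v',\omega)>0$, which proves the claim.

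\smallskip
\emph{Step 3: conclusion.} Fix $\zeta\in\fa$ as in the claim. The function $\psi^\zeta$ has mean zero on $\BB$, so it is negative somewhere. By continuity there are $c_1>0$, a non-empty open set $O\se\BB$ and a local section $\Omega$ through $1$ such that
$$\int_\Omega\int_{L_1}\psi_\rho\big(\Ad(h^{-1})\xi\big)\chi_k(h)\,dh\,dk\leq-c_1$$
for all $\xi\in O$ and all small $\rho$ in our sequence. By~\eqref{eq:psibar}, for each $\rho$ some $\xi\in O$ satisfies $\bar\psi_\rho(\xi)\leq C\rho^2$. For this $\xi$, Lemma~\ref{lem:test} gives
$$c_1\eps\rho^2\leq C\big(|b_g|^2+\rho^4+\eps^2\rho^2\big).$$
It remains to take $\eps=A\rho^2$ with $A$ a large constant.
\end{proof}

\subsection{Splitting off a Hilbertian part}
\begin{proof}[Proof of Theorem~\ref{thm:P}(2)]
Let $g=\exp(\eps\zeta)$ be as in Proposition~\ref{prop:move}. Put $z_\eps=b_g/|b_g|$ and $\varphi_\eps(k)=\sum_i\mu_i\la z_\eps,ky_i\ra$. Since $y$ is conical, $\int_L\varphi_\eps\leq0$. On the other hand,
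$$\mu c_0\eps\leq\mu|b_g|=\int_L\varphi_\eps(\kappa(gk))\,dk\leq\int_L\varphi_\eps+C\eps\|\varphi_\eps\|_\infty .$$
The $\varphi_\eps$ are uniformly bounded and equicontinuous. It follows that $\|\varphi_\eps\|_\infty$ is bounded below and that $\int_L\varphi_\eps\to0$.

Let $z$ be the limit of the $z_\eps$ in an ultrapower $Y'$ of $Y$, which is again a cone. The function $x\mapsto\sum_i\mu_i\int_L\la x,ky_i\ra\,dk$ is non-positive on $Y'$ and vanishes at the unit vector $z$. However, $\sum_i\mu_i\la z,ky_i\ra$ is not identically zero in $k$.

Let $Y''$ be the completed tangent cone at $z$ of the unit sphere of $Y'$. For $x\in Y'$ making an angle $\vartheta\in[0,\pi]$ with $z$, let $x^\perp\in Y''$ be the vector of norm $|x|\sin\vartheta$ pointing towards $x$. The map $x\mapsto(\la z,x\ra,x^\perp)$ from $Y'$ to $\R\times Y''$ preserves norms. It is $1$-Lipschitz by CAT(1) comparison in the unit sphere. Hence
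$$x\longmapsto\big(k\mapsto\la z,kx\ra,\ k\mapsto(kx)^\perp\big)$$
is an equivariant, $1$-Lipschitz, norm-preserving map from $Y$ to $\mathrm{L}^2(L,\R)\times\mathrm{L}^2(L,Y'')$. Let $(f,y')$ be the image of $y$.

The choice of $z$ shows that $f$ is centred at $0$ and that $V(f)>0$; in particular $U(f)>0$. The first variation formula at the maximum point $z$ gives $\sum_i\mu_i\int_L\la w,(ky_i)^\perp\ra\,dk\leq0$ for all $w\in Y''$. So $y'$ is also centred at $0$. Therefore
$$V(f)+V(y')=V(y),\qquad E(f)+E(y')\leq E(y).$$
By Theorem~\ref{thm:P}(1) we have $D(f)=D(y')=0$.

Lemma~\ref{lem:linear} now gives $|f_{i_0}-nf_{j_0}|^2=\lambda V(f)$, whence
$$d(y'_{i_0},ny'_{j_0})^2\leq d(y_{i_0},ny_{j_0})^2-\lambda V(f).$$
Since $P(y')\leq P(y)$, this implies $B(y')\geq B(y)\geq1$. But $T(y')\leq T(y)$ and $U(y')\leq U(y)-U(f)<U(y)$. This contradicts the minimality of $y$.
\end{proof}

\section{Rigidity in higher rank}\label{sec:high}
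Let $X$ be as in Theorem~\ref{thm:B}. We shall use non-evanescence in the following form. The subgroup $K$ is maximal in $G$. So any compact symmetric set $Q$ that strictly contains $K$ generates $G$, and by Baire's theorem every compact set lies in a power of $Q$. The convex function $\sup_{g\in Q}d(gx,x)$ therefore has bounded sublevel sets. It thus grows at least linearly with the distance to a base point.

\subsection{Balanced alcoves}
Fix an alcove with vertices $p_0=0,p_1,\dots,p_r$ and a scale $\delta>0$. Consider the compact groups
$$G_i=e^{\delta p_i}\,L_{p_i}M\,e^{-\delta p_i}.$$
Then $G_0=K$. For $i\neq0$ we have $G_i\not\se K$, since $G_i$ contains $e^{\delta p_i}s_\beta e^{-\delta p_i}$ for a root with $\beta(p_i)\neq0$. The weights~\eqref{eq:mu} at the vertex $p_i$ are
$$\mu_{ij}=\sum_{l\neq i,j}\frac{\la p_j-p_i,\,p_j-p_l\ra}{|p_j-p_i|^2}\qquad(j\neq i).$$
They satisfy
\begin{equation}\label{eq:garland}
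\mu_{ij}+\mu_{ji}=r-1.
\end{equation}
Moreover $\mu_{i0}>0$ for $i\neq0$, because $\Phi$ is irreducible.

\begin{lemma}\label{lem:balanced}
There are points $q_i\in X^{G_i}$ such that each $q_i$ minimizes $\sum_{j\neq i}\mu_{ij}\,d(\cdot,q_j)^2$ on $X^{G_i}$.
\end{lemma}

\begin{proof}
Let $(P_{ij})$ be the stochastic matrix with zero diagonal whose rows are proportional to those of $(\mu_{ij})$. For $q\in\prod X^{G_i}$, let $\nu_i(q)$ be the average, with weights $P_{ij}$, of the invariant probability measures on the orbits $G_iq_j$. Put $\Theta(q)_i=b(\nu_i(q))$. We seek a fixed point of $\Theta$. By~\eqref{eq:W1},
\begin{equation}\label{eq:Theta}
d(\Theta(q)_i,\Theta(q')_i)\leq\sum_jP_{ij}\,d(q_j,q'_j).
\end{equation}
Let $I$ be the set of indices accessible from $0$ under $P$. It has at least two elements. Since $P_{i0}>0$ for $i\neq0$, it carries a strictly positive stationary distribution $\pi$. It suffices to find the $q_i$ with $i\in I$, because $\Theta$ is then a strict contraction in the remaining coordinates. So we work in $\prod_{i\in I}X^{G_i}$, with the $\ell^2(\pi)$-metric. This is a CAT(0) space on which $\Theta$ is $1$-Lipschitz.

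Choose base points $x_i\in X^{G_i}$. For $\eps>0$, the contraction principle provides $q=q^\eps$ such that each $q_i$ is the barycentre of $(\nu_i(q)+\eps\delta_{x_i})/(1+\eps)$. By~\eqref{eq:var},
$$d(q_i,x_i)^2+\sum_jP_{ij}\,d(q_i,q_j)^2\leq\sum_jP_{ij}\,d(x_i,q_j)^2 .$$
Put $\rho=\max_id(q_i,x_i)$ and average this inequality against $\pi$. The quadratic terms $d(q_i,x_i)^2$ cancel by stationarity, leaving
$$\sum_{i,j}\pi_iP_{ij}\,d(q_i,q_j)^2\leq C(1+\rho).$$
So $d(q_i,q_0)=O(\sqrt{1+\rho})$ for all $i\in I$. For $0\neq i\in I$, the set $K\cup G_i$ thus moves $q_0$ by $O(\sqrt{1+\rho})$, while $d(q_0,x_0)\geq\rho-O(\sqrt{1+\rho})$. By linear growth, $\rho$ is bounded independently of $\eps$.

It follows that $d(\Theta(q^\eps),q^\eps)\to0$ as $\eps\to0$. The unique minimizer of $\limsup_md(\cdot,q^{1/m})^2$ is then fixed by $\Theta$.
\end{proof}

The identity component of the stabilizer of $p_j-p_i$ is the same in $L_{p_i}$ and in $L_{p_j}$, and it commutes with $e^{\delta(p_j-p_i)}$. Hence $y^{(i)}=(e^{-\delta p_i}q_j)_{j\neq i}$ is a configuration for the vertex $p_i$. Its centre is $e^{-\delta p_i}q_i$; here we use that $M$ fixes every $q_j$. Each edge of the alcove avoids exactly $r-1$ vertices, so~\eqref{eq:garland} yields
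$$\sum_iD(y^{(i)})=(r-1)\sum_{j<l}d(q_j,q_l)^2-\sum_{i<j}(\mu_{ij}+\mu_{ji})\,d(q_i,q_j)^2=0.$$
By Theorem~\ref{thm:P}(1), we conclude that
\begin{equation}\label{eq:allzero}
D(y^{(i)})=0\qquad(i=0,\dots,r).
\end{equation}

\subsection{An axis through a fixed point of $K$}
For an isometry $g$, let $\Min(g)$ be the closed convex set of points of minimal displacement.

\begin{prop}\label{prop:axis}
There is a non-zero $u\in\fa$ such that $X^K\cap\Min(e^{\delta u})\neq\varnothing$ for every $\delta>0$.
\end{prop}

\begin{proof}
The affine Weyl group acts on $X^M$ through $N_G(\fa)/M$, the translation by $v$ acting as $e^{\delta v}$. The stabilizer of $p_i$ is generated by reflections that are represented in $G_i$. So $p_i\mapsto q_i$ extends to an equivariant map $f$ from the set of all vertices to $X^M$.

Let $x$ be an irreducible vertex. By~\eqref{eq:allzero} and Theorem~\ref{thm:P}(2), there is $c_x\geq0$ with the following properties.
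\begin{itemize}
\item[(a)] For any neighbours $x',x''$ of $x$, we have $d(f(x'),f(x''))\geq c_x|x'-x''|$. Equality holds if $x,x',x''$ lie in a common alcove, because $E=V$.
\item[(b)] For every alcove at $x$, with other vertices $x_j$ and weights $\mu_j$, we have
$$\textstyle\sum_j\mu_j\,d(f(x),f(x_j))^2=c_x^2\sum_j\mu_j|x-x_j|^2 .$$
\end{itemize}

Call $x$ \emph{symmetric} if $\beta(2x)\in\Z$ for all $\beta\in\Phi$. The map $x'\mapsto2x-x'$ then permutes the alcoves. Let $x$ be irreducible and symmetric. By~(a),
$$d(f(x),f(x_j))+d(f(x),f(2x-x_j))\geq d(f(x_j),f(2x-x_j))\geq2c_x|x-x_j| .$$
Compare this with the sum of the identities~(b) for two opposite alcoves. Whenever $\mu_j>0$, we find that $f(x)$ is the midpoint of $f(x_j)$ and $f(2x-x_j)$, at distance $c_x|x-x_j|$ from both. This applies in particular if $x_j$ is irreducible.

Suppose that $\Phi$ is not of type $\mathrm G_2$. Then our alcove has a non-zero vertex $p$ which is irreducible and symmetric. In the classical reduced types and in types $\mathrm E_6$ and $\mathrm E_7$, take a minuscule coweight, for which $\Phi_p=\Phi$. In types $\mathrm{BC}_r$, $\mathrm F_4$ and $\mathrm E_8$, take the vertex with $\Phi_p$ of type $\mathrm C_r$, $\mathrm B_4$ and $\mathrm D_8$ respectively; the corresponding coefficient of the highest root is $2$. The points of $\Z p$ are then irreducible symmetric vertices, and consecutive ones are adjacent. So each $f(mp)$ is the midpoint of $f((m-1)p)$ and $f((m+1)p)$.

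In type $\mathrm G_2$, let $p$ be the vertex of type $\mathrm A_2$. The vertices on $\R p$ are $0,\ p,\ \frac32p,\ 2p$ modulo $3p$. The vertex $0$ is symmetric, so the broken geodesic through their images is straight at $f(0)$, and $d(f(0),f(p))=c_0|p|$. The alcove has a right angle at its third vertex, so the corresponding weight at $p$ vanishes and~(b) gives $c_p=c_0$. By the equality in~(a) at the translates of $0$, the edges of length $|p|/2$ are also scaled by $c_0$. Straightness at $f(p)$ and $f(2p)$ now follows from~(a) at these vertices. Straightness at $f(\frac32p)$ follows from~(a) at a translate of $0$ adjacent to both $p$ and $2p$.

In all cases, $f$ maps the vertices of $\R p$ at constant speed to a geodesic line, or else to a single point. Let $u$ be a non-zero multiple of $p$ that is a translation of the affine Weyl group. It does not depend on $\delta$, and $q_0=f(0)$ lies in $X^K\cap\Min(e^{\delta u})$.
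\end{proof}

\subsection{The convex orbit}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $\delta=2^{-m}$, the sets in Proposition~\ref{prop:axis} form a decreasing sequence of non-empty closed convex sets. They are bounded, by non-evanescence applied to $K\cup\{e^{\pm\delta u}\}$. Hence they have a common point $o$; see~\cite{Mo1}. By continuity, $s\mapsto e^{su}o$ is a geodesic of constant speed, possibly zero. Since $K$ fixes $o$, the same holds for all translates of $u$ under the Weyl group. These translates span $\fa$.

For commuting isometries, $\Min(g)\cap\Min(g')\se\Min(gg')$. This is clear if $g$ is elliptic, and otherwise follows from the product decomposition of $\Min(g)$ in~\cite[II.6.8]{BH}. Thus $o\in\Min(e^v)$ for all $v\in\fa$, and $v\mapsto d(o,e^vo)$ is a seminorm on $\fa$. It satisfies the parallelogram law by~\eqref{eq:Q}, and it is invariant under the Weyl group. So it equals $c|v|$ for some $c\geq0$. The decomposition $G=K\exp(\fa)K$ finishes the proof.
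\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} in higher rank]
Let $X$ be a model space. Suppose that $G$ fixes a point at infinity. Being perfect, it preserves the associated Busemann function. This function is unbounded, which contradicts cocompactness. As $X$ is proper, the action is therefore non-evanescent. The orbit provided by Theorem~\ref{thm:B} is closed and convex, so it equals $X$ by minimality. Finally $c>0$, since $X$ is not a point.
\end{proof}

\section{Exotic spaces in rank one}\label{sec:one}
In this section $G$ has rank one. We scale $G/K$ so that its sectional curvature is at most $-4$.

\subsection{Construction of the spaces $C_t$}
Let $\mathcal V$ be the space of trace-free symmetric endomorphisms of $\fp$, with the Hilbert--Schmidt norm. Since $K$ is transitive on the unit sphere of $\fp$, it fixes no non-zero element of $\mathcal V$. Hence $K$ has a unique fixed point $o$ in the vector bundle $\mathcal E=G\times_K\mathcal V$. The orbit of $o$ is the zero section, and $\dim\mathcal E=(n^2+3n-2)/2$.

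The canonical connection provides a $G$-invariant metric $g_*=g_{\mathrm{hor}}+g_{\mathrm{ver}}$ on $\mathcal E$. The zero section is totally geodesic, being the fixed set of $y\mapsto-y$. The function $\phi(y)=|y|^2/2$ has Hessian $g_{\mathrm{ver}}$, because its gradient generates the dilations of the fibres. At $y\in\mathcal E$, let $h$ be the quadratic form $w\mapsto\la yw,w\ra$, pulled back from the base. For $\Lambda>0$, put
$$g_t=e^{2\Lambda\phi}\,(g_*+t\,h).$$

At a point of the zero section, the $g_0$-curvature of a plane $\Pi$ equals its $g_*$-curvature minus $\Lambda$ times the trace of $g_{\mathrm{ver}}$ on $\Pi$. This trace vanishes only for planes tangent to the zero section, and these have curvature at most $-4$. By compactness of the Grassmannian, we can fix $\Lambda$ so that $g_0$ has curvature at most $-3$ along the zero section. It then has curvature at most $-2$ on some tube $\mathcal N=\{|y|\leq\rho\}$.

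On $\ker d\phi$, the $g_0$-Hessian of $\phi$ is $g_{\mathrm{ver}}+\Lambda|y|^2g_*$. So every tube has strictly convex boundary. The group $G$ acts cocompactly on $\mathcal N$. Hence there is $t_0>0$ such that, for $0\leq t<t_0$, the form $g_t$ is a Riemannian metric on $\mathcal N$ with curvature at most $-1$ and strictly convex boundary. The associated length space is proper, simply connected and locally CAT($-1$). It is therefore CAT($-1$) by~\cite[II.4.1]{BH}.

Let $C_t$ be the closed convex hull of $Go$ in $(\mathcal N,g_t)$. It is proper, cocompact and CAT($-1$). Minimality follows as in~\cite{MP}: every non-empty closed convex invariant set contains a $K$-fixed point, hence contains $o$.

We have $C_0=G/K$. Any fixed smaller tube is $g_t$-convex once $t$ is small enough, and then contains $C_t$. Since $g_t\to g_0$ uniformly, it follows that $(C_t,o)$ converges to $G/K$ as $t\to0$.

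\subsection{Distinguishing the spaces}
All the $g_t$ induce the same Riemannian metric on $Go$. Its second fundamental form satisfies $\la\mathrm{II}(w,w),y\ra=-\frac t2\la yw,w\ra$. So a unit speed geodesic $\gamma$ of $Go$ has squared geodesic curvature $t^2(n-1)/4n$ in $\mathcal N$. The usual expansion of chord length gives
\begin{equation}\label{eq:chord}
d_{C_t}(\gamma(0),\gamma(s))=s-\frac{(n-1)\,t^2}{96\,n}\,s^3+o(s^3)\qquad(s\to0^+).
\end{equation}

Next, the identity component of $I=\Isom(C_t)$ is the image of $G$. We follow the argument of~\cite[\S4.1]{MP}. This image is closed, connected and cocompact in $I$, and minimality rules out non-trivial compact normal subgroups. So $I$ is a Lie group, by the Gleason--Yamabe theorem. The space $C_t$ is irreducible and is not a line, and $I^\circ$ acts on it minimally and without fixed point at infinity. By~\cite[Theorem~1.10]{CM1}, the amenable radical of $I^\circ$ is trivial. Thus $I^\circ$ is semisimple without compact factors. By the Karpelevich--Mostow theorem~\cite{Mos}, its Lie algebra has a Cartan decomposition extending that of $\fg$. Cocompactness forces the two non-compact parts to coincide, so the Lie algebras are equal.

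\begin{proof}[End of the proof of Theorems~\ref{thm:D} and~\ref{thm:A}]
By the above, $Go$ is the set of points of $C_t$ fixed by some maximal compact subgroup of $\Isom(C_t)^\circ$. A homothety $C_t\to C_{t'}$ therefore maps $Go$ onto $Go$. It induces a homothety of the length metric of $G/K$, whose ratio must be $1$ because $G/K$ is not flat. Now~\eqref{eq:chord} gives $t=t'$.
\end{proof}

\section{Further results: uniform lattices}\label{sec:lat}
We deduce Corollary~\ref{cor:C} by inducing the action, following the strategy of~\cite{Mo1}.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(1) Let $\widehat X$ be the space of locally square-integrable maps $f\colon G\to X$ with $f(\gamma g)=\gamma f(g)$. We give it the $\mathrm L^2$-metric for the invariant probability measure on $\Gamma\backslash G$. This is a complete CAT(0) space on which $G$ acts continuously by right translations~\cite{Mo1}.

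We check that this action is non-evanescent. Let $F$ be a relatively compact fundamental domain, and let $S\ni1$ be a finite set witnessing non-evanescence for $\Gamma$. Let $Q$ be a compact set containing $F^{-1}SF$. Then
$$\sum_{\gamma\in S}\int_F\int_Fd\big(f(g),\gamma f(g')\big)^2\,dg'\,dg\leq C\sup_{h\in Q}d(f,hf)^2 .$$
Suppose that the right-hand side is bounded. Then some value $x=f(g)$ lies at bounded $\mathrm L^2(F)$-distance from each of the maps $\gamma f$ with $\gamma\in S$. So $S$ moves $x$ by a bounded amount. Hence $x$, and with it $f$, stays in a bounded set.

Let $f\in\widehat X^K$ and $c\geq0$ be given by Theorem~\ref{thm:B}. For non-zero $v\in\fp$, consider the function $\alpha_v(g)=d(f(g),f(ge^v))$ on $\Gamma\backslash G$. It satisfies
$$\|\alpha_v\|_2=c|v|,\qquad\alpha_{2v}(g)\leq\alpha_v(g)+\alpha_v(ge^v).$$
The case of equality in Minkowski's inequality shows that $\alpha_v$ is invariant under $e^v$. By Moore's ergodicity theorem~\cite{Moo}, it is almost everywhere equal to $c|v|$. Since $G=\exp(\fp)K$, Fubini's theorem gives
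$$d(f(g),f(g'))=c\,d_{G/K}(gK,g'K)\qquad\text{for almost all }(g,g').$$
Restrict $f$ to a generic dense sequence and extend it by continuity. We obtain a map $G/K\to X$ that multiplies distances by $c$ and agrees with $f$ almost everywhere. It is therefore $\Gamma$-equivariant. If $c=0$, its value is a fixed point.

(2) It suffices to show that the action is non-evanescent, since it has no fixed point. Suppose that a finite generating set $S$ has bounded displacement along an unbounded sequence $\gamma_mx_m$, where $\gamma_m\in\Gamma$ and the $x_m$ lie in a compact set. By properness, the tuples $(\gamma_m^{-1}s\gamma_m)_{s\in S}$ take only finitely many values. Hence the centre of $\Gamma$ is infinite. This contradicts the Borel density theorem.
\end{proof}

\end{document}
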